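\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Top}{\mathrm{top}}
\newcommand{\slack}{\operatorname{sl}}
\newcommand{\sgn}{\operatorname{sgn}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Nilmanifolds that force entropy]{Nilmanifolds on Which Every Geodesic Flow Has Positive Topological Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Topological entropy, geodesic flows, magnetic flows, nilmanifolds, closed geodesics}

\begin{abstract}
We show that there are closed nilmanifolds that carry no Riemannian or Finsler metric of zero topological entropy, although their fundamental groups have polynomial growth and their universal covers are contractible. Our first example is 5-step and has dimension 10. For every metric on it, invariant or not, the entropy is positive and the number of closed geodesics grows exponentially. A large class of magnetic flows on the same manifold has positive entropy on all high energy levels. Our second result gives 4-step examples. By a theorem of Butler there are no 2-step examples.
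\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

Let $M$ be a closed connected manifold and let $F$ be a Finsler metric on $M$. Finsler metrics are assumed smooth off the zero section and strongly convex, but not necessarily reversible; the main case is $F(v)=\sqrt{g(v,v)}$ for a Riemannian metric $g$. The metric determines a geodesic flow on its unit sphere bundle. A Riemannian metric $g$ together with a closed 2-form $\sigma$ determines the flow of the magnetic system $(M,g,\sigma)$, which is the geodesic flow when $\sigma=0$. Up to a constant change of time, the motion at speed $v$ in the field $\sigma$ is the motion at unit speed in the field $\sigma/v$, so high energy is the same as weak field.

\bigskip

\noindent A set of initial conditions for a flow on a compact metric space is $(T,r)$-separated if the orbits of any two of them are more than $r$ apart at some time in $[0,T]$. The topological entropy $h_\Top$ is the supremum over $r>0$ of the exponential growth rate in $T$ of the largest size of such a set. A basic question, stated for instance by Paternain and Petean \cite{pp_zero}, is which closed manifolds admit a metric whose geodesic flow has zero topological entropy.

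\bigskip

\noindent The known obstructions come from exponential growth in the topology of the loop space. Dinaburg \cite{dinaburg} showed that the entropy is positive whenever $\pi_1(M)$ grows exponentially. For simply connected $M$, the work of Gromov, Yomdin, Paternain and Ma\~n\'e gives the same conclusion when the Betti numbers of the based loop space grow exponentially; see \cite{paternain_book}. Macarini and Schlenk \cite{macarini_schlenk} extended both results to Reeb flows. Paternain and Petean \cite{pp_zero} ask what restrictions there are when $\pi_1(M)$ is infinite and of subexponential growth, and they find restrictions on the topology of the universal cover. None of these results applies to a nilmanifold $\Gamma\backslash G$, where $G$ is a simply connected nilpotent Lie group and $\Gamma$ is a cocompact discrete subgroup: the group $\Gamma$ has polynomial growth and $G$ is contractible.

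\bigskip

\noindent Work on the entropy of nilmanifolds has concentrated on left-invariant metrics. Butler \cite{butler_wild} proved that on a 2-step nilmanifold all of them have zero entropy. On 3-step nilmanifolds, and on quotients of the unipotent upper triangular groups of size at least four, left-invariant metrics of positive entropy were found by Butler \cite{butler_positive}, \cite{butler_scattering} and by Butler and Gelfreich \cite{but_gel}. Butler and Gelfreich ask which left-invariant metrics have zero entropy, and suggest that on their manifolds none does. Epstein \cite{epstein} transferred these results to left-invariant magnetic flows on 2-step nilmanifolds. He showed that a rational field vanishing on the derived algebra gives zero entropy, and he gave an example with positive entropy on arbitrarily high energy levels.

\bigskip

\noindent In this paper we show that a nilpotent fundamental group can by itself rule out zero entropy, for all metrics. Let $\mathcal{P}_F(T)$ be the number of periodic orbits of the geodesic flow of $F$ with least period at most $T$. We say that $M$ \emph{forces entropy} if, for every Finsler metric $F$ on $M$,
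\begin{align*}
h_\Top(F)>0 \qquad\text{and}\qquad \liminf_{T\to\infty}\frac1T\log\mathcal{P}_F(T)>0 .
\end{align*}
Let $J$ consist of the six pairs $(i,j)$ of nonnegative integers with $i+j\le 2$, together with $(2,1)$ and $(0,3)$. Let $\mathfrak g$ be the Lie algebra with basis $X$, $Y$ and $Z_{ij}$, $(i,j)\in J$, in which the $Z_{ij}$ commute and
\begin{align} \label{eq:the algebra}
[X,Y]=Z_{00},\qquad [X,Z_{ij}]=Z_{i+1,j},\qquad [Y,Z_{ij}]=Z_{i,j+1}.
\end{align}
Here $Z_{ij}=0$ if $(i,j)\notin J$. This algebra is 5-step nilpotent and has dimension 10. Its structure constants are rational, so the corresponding simply connected group has cocompact discrete subgroups. Our first result is the following.

\begin{thm} \label{thm:ten}
Let $G$ be the simply connected Lie group with Lie algebra \eqref{eq:the algebra}, and let $\Gamma<G$ be any cocompact discrete subgroup. Then $\Gamma\backslash G$ forces entropy. In particular, it admits no Riemannian metric of zero topological entropy.
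\end{thm}

\noindent The obstruction depends only on nilpotent quotients of the fundamental group, and it is already present in step four. Let $\mathcal N_{r,k}$ denote the free $k$-step nilpotent group on $r$ generators.

\begin{thm} \label{thm:free}
There is an integer $r_0$ with the following property. If $M$ is a closed connected manifold and a finite index subgroup of $\pi_1(M)$ surjects onto $\mathcal N_{2,5}$ or onto $\mathcal N_{r_0,4}$, then $M$ forces entropy.
\end{thm}

\begin{cor} \label{cor:free}
Nilmanifolds that force entropy exist in every step $k\ge4$, and also in every dimension $n\geq 10$. For all but finitely many pairs $(r,k)$ with $r\ge2$ and $k\ge4$, the nilmanifold with fundamental group $\mathcal N_{r,k}$ forces entropy.
\end{cor}

\noindent To our knowledge, these are the first closed manifolds without metrics of zero entropy for which the fundamental group and the homology of the loop space of the universal cover both grow at most polynomially. On these nilmanifolds only polynomially many free homotopy classes contain a loop of length at most $T$, so most of the closed geodesics we find cannot be told apart by homotopy. Moreover, nilmanifolds carry free circle actions, so the infimum of the entropy over Riemannian metrics of volume one is zero \cite{pp_minimal}. In our examples this infimum is not attained. By Butler's theorem, no nilmanifold of step at most two forces entropy. We do not settle the 3-step case; the remark at the end of the paper explains why our method stops at step four.

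\bigskip

\noindent The proof also applies to magnetic flows. In contrast to the zero entropy theorem of \cite{epstein}, we have the following.

\begin{thm} \label{thm:magnetic}
Let $M=\Gamma\backslash G$ be as in Theorem \ref{thm:ten} and let $g$ be any Riemannian metric on $M$. Let $\sigma$ be a closed 2-form cohomologous to a left-invariant form whose restriction to $[\mathfrak g,\mathfrak g]$ is zero. Then the flow of $(M,g,\sigma)$ has positive topological entropy on every sufficiently high energy level. If $\sigma$ is exact, this holds on every level above Ma\~n\'e's critical value.
\end{thm}

\noindent The main tool is a variational substitute for symplectic reduction. For a left-invariant metric on a metabelian nilpotent group, reduction turns geodesics into trajectories of a particle in $\R^n$ in a polynomial electromagnetic field; see \cite{blp}, and \cite{epstein} for reduction by a central circle. A general metric has no symmetry by which to reduce. We show that the polynomial magnetic fields are nevertheless present: on an abelian cover of $M$ there are \emph{closed} 1-forms which, at a large scale, look like the non-closed potentials of these fields. Subtracting a closed form from the metric does not change the geodesics, but it changes which of them minimize. We then construct polynomial fields whose minimizing loops are confined to a region of $\R^n$ with a fundamental group of exponential growth. This region plays the part that $M$ plays in Dinaburg's theorem.

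\bigskip

\noindent Several ingredients have well-known sources. The use of closed 1-forms to select minimizers is due to Mather \cite{mather}. That isolated minimizers of a limit functional give local minimizers before the limit is a principle of Kohn and Sternberg \cite{kohn_sternberg}; we need a version that is uniform in the length of the curve. Our loops follow the zero set of a magnetic field, as in Montgomery's abnormal minimizers \cite{montgomery}. Constrained minimization is used to produce chaotic geodesics, under hypotheses on the metric, in \cite{bolotin_rabinowitz} and \cite{admm}.

\bigskip

\noindent In Section \ref{sec:forms} we construct the closed 1-forms, and in Section \ref{sec:entropy} we derive from them a criterion for positive entropy. Section \ref{sec:five} contains the proofs of Theorems \ref{thm:ten} and \ref{thm:magnetic}, and Section \ref{sec:four} those of Theorem \ref{thm:free} and Corollary \ref{cor:free}.

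\section{Magnetic fields via closed 1-forms} \label{sec:forms}

\noindent Let $\B$ be a finite-dimensional space of closed 2-forms $B=\sum_{i<j}B_{ij}\,dx_i\wedge dx_j$ on $\R^n$ with polynomial coefficients. We assume that $\B$ is invariant under translations and dilations. Then $\B$ is spanned by homogeneous forms, and it is closed under the partial derivatives $\partial_i$, applied to the coefficients.

\bigskip

\noindent We associate a Lie algebra to $\B$ by giving its structure equations. Its dual is $\R^n\oplus\B$. Write $e_1,\dots,e_n$ for the basis of the first summand and $\theta(B)$ for the element $B$ of the second, and set
\begin{align} \label{eq:structure}
de_i=0,\qquad d\theta(B)=\sum_{i<j}B_{ij}(0)\,e_i\wedge e_j-\sum_i e_i\wedge\theta(\partial_iB).
\end{align}
Then $d^2\theta(B)=0$, because $dB$ vanishes at the origin and partial derivatives commute. So \eqref{eq:structure} defines a Lie algebra. It is graded if $e_i$ has weight $1$ and $\theta(B)$ has weight $m+2$ when the coefficients of $B$ are homogeneous of degree $m$. Hence it is nilpotent, of step at most $m+2$ if all coefficients have degree at most $m$. Let $G(\B)$ be the simply connected group, and let $\mathrm{pr}:G(\B)\to\R^n$ be the homomorphism with differential $(e_1,\dots,e_n)$.

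\begin{defn}
A \emph{$\B$-structure} on a closed connected manifold $M$ is a homomorphism $\rho:\pi_1(M)\to G(\B)$ such that $\Lambda=\mathrm{pr}(\rho(\pi_1(M)))$ is a lattice in $\R^n$.
\end{defn}

\noindent Fix a $\B$-structure and a Finsler metric $F$ on $M$. Let $\widehat M\to M$ be the connected cover with deck group $\Lambda$ defined by $\mathrm{pr}\circ\rho$. Since $G(\B)$ is contractible, there is a smooth $\rho$-equivariant map $\Phi$ from the universal cover of $M$ to $G(\B)$. The pullbacks by $\Phi$ of the left-invariant forms $e_i$ and $\theta(B)$ descend to forms on $M$ that satisfy \eqref{eq:structure}. We keep the same names for these forms and for their lifts to $\widehat M$. The map $\mathrm{pr}\circ\Phi$ descends to a $\Lambda$-equivariant map
\begin{align*}
\Pi:\widehat M\to\R^n,\qquad \Pi^*dx_i=e_i .
\end{align*}
Since $M$ is compact and $\Lambda$ is a lattice, $\Pi$ is proper and Lipschitz, and every point of $\R^n$ is within a bounded distance of its image. For $0<\eps\le1$ put $\Pi_\eps=\eps\Pi$.

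\bigskip

\noindent If $\alpha$ is a potential for $B$, then $\Pi_\eps^*\alpha$ is a primitive of $\Pi_\eps^*B$ of size $\eps$. The next lemma gives a much smaller primitive.

\begin{lem} \label{lem:primitive}
Let $B\in\B$ and let $V\subset\R^n$ be bounded. There is a constant $C$ such that, for every $\eps\in(0,1]$, the form $\Pi_\eps^*B$ has a primitive $\Theta_\eps$ on $\widehat M$ with
\begin{align*}
|\Theta_\eps(v)|\le C\eps^2F(v)
\end{align*}
for all vectors $v$ based in $\Pi_\eps^{-1}(V)$.
\end{lem}

\begin{proof}
For $z\in\R^n$ let $B^z\in\B$ be the form with coefficients $B^z_{ij}(x)=\eps^2B_{ij}(\eps z+\eps x)$. Define $\Theta_\eps$ at a point $q\in\widehat M$ to be the value at $q$ of $\theta(B^z)$, where $z=\Pi(q)$. Since $\partial B^z/\partial z_i=\partial_iB^z$, the product rule and \eqref{eq:structure} give, at $q$,
\begin{align*}
d\Theta_\eps=\sum_ie_i\wedge\theta(\partial_iB^z)+d\theta(B^z)=\sum_{i<j}\eps^2B_{ij}(\eps z)\,e_i\wedge e_j=\Pi_\eps^*B .
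\end{align*}
When $\eps z\in V$, the form $\eps^{-2}B^z$ stays in a bounded subset of $\B$. The estimate follows, because $\theta$ is linear and its values are forms on the compact manifold $M$.
\end{proof}

\noindent Consequently, if $V$ is open and $\alpha$ is a 1-form on $V$ with $d\alpha=B$, then
\begin{align} \label{eq:omega}
\omega_\eps=\Pi_\eps^*\alpha-\Theta_\eps
\end{align}
is a closed 1-form on $\Pi_\eps^{-1}(V)$. Measured in the rescaled metric $\eps F$, it differs from the magnetic potential $\Pi_\eps^*\alpha$ by at most $C\eps$.

\section{Topological entropy} \label{sec:entropy}

\noindent In this section we reduce positivity of the entropy to a statement about curves in $\R^n$. All curves are Lipschitz. A \emph{norm} $\|\cdot\|$ is a convex, positively homogeneous function that is positive away from the origin; it need not be even. The dual norm is $\|\xi\|_*=\max\{\xi(v):\|v\|\le1\}$. The Euclidean norm is written $|\cdot|$, and distances in $\R^n$ are Euclidean.

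\subsection{The stable norm}

Let $d$ be the distance function of $F$ on $\widehat M$, and fix $p_0\in\widehat M$. The function $u\mapsto d(p_0,u\cdot p_0)$ on $\Lambda$ is subadditive and lies between two positive multiples of $|u|$. It is therefore asymptotic, as $|u|\to\infty$, to a unique norm $\|\cdot\|$ on $\R^n$, called the \emph{stable norm}. See \cite[Section 8.5]{bbi}; the symmetry of $d$ is not needed for this. Every point of $\widehat M$ is within a bounded distance of $\Lambda\cdot p_0$, so for each bounded set $V\subset\R^n$
\begin{align} \label{eq:stable}
\lim_{\eps\to0}\ \sup_{p,q\in\Pi_\eps^{-1}(V)}\Big|\,\eps\, d(p,q)-\|\Pi_\eps(q)-\Pi_\eps(p)\|\,\Big|=0 .
\end{align}
The stable norm depends only on $F$ and the homomorphism $\pi_1(M)\to\Lambda$. Even for Riemannian $F$ it need not be smooth or strictly convex, so we shall have to work with arbitrary norms.

\subsection{Traps}

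Fix a norm on $\R^n$, and consider the following data:
\begin{enumerate}
\item a bounded connected open set $V\subset\R^n$ and a compact set $K\subset V$;
\item a 1-form $\alpha$, smooth near $\overline V$, with $\|\alpha\|_*<1$ on $\overline V$;
\item a homomorphism $\varphi$ from $\pi_1(V)$, based at a point of $K$, to the free group on two letters $a,b$, such that $a$ and $b$ are the images of loops in $K$.
\end{enumerate}
The \emph{action} of a curve $c$ in $V$ is
\begin{align*}
A(c)=\int\big(\|\dot c\|-\alpha(\dot c)\big)\,dt .
\end{align*}
The integrand is nonnegative. Through $\varphi$, a closed curve in $V$ determines a conjugacy class in the free group, which we call its \emph{class}. The class is \emph{positive} if it contains a nonempty word in $a$ and $b$ without inverses.

\bigskip

\noindent Let $c$ be a closed curve in $V$. A subarc of $c$ is allowed to be all of $c$, cut at a point. A \emph{replacement} for a subarc $c_1$ is a curve $c_2$ in $K$ with the same endpoints such that the loop $c_1c_2^{-1}$ has trivial class. A replacement for $c$ itself is a closed curve in $K$ of the same class. We call $c$ \emph{$\eta$-tight} if
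\begin{align} \label{eq:tight}
A(c_1)\le4A(c_2)+\eta
\end{align}
whenever $c_1$ is $c$ or a subarc of $c$, and $c_2$ is a replacement for $c_1$.

\begin{defn}
The data $(V,K,\alpha,\varphi)$ form a \emph{trap} if there is $\eta>0$ such that every $\eta$-tight closed curve in $V$ of positive class is contained in $K$.
\end{defn}

\begin{thm} \label{thm:criterion}
Let $M$ have a $\B$-structure and let $F$ be a Finsler metric on $M$. Suppose that there is a trap for the stable norm of $F$ with $d\alpha\in\B$. Then $h_\Top(F)>0$ and $\liminf_{T\to\infty}T^{-1}\log\mathcal P_F(T)>0$.

If moreover $F$ comes from a Riemannian metric $g$, and $\sigma$ is a closed 2-form on $M$ whose lift to $\widehat M$ is exact, then the unit speed flow of $(M,g,\lambda\sigma)$ has positive topological entropy whenever $|\lambda|$ is small enough.
\end{thm}

\subsection{Closed geodesics from traps}

We fix notation for the proof of Theorem \ref{thm:criterion}. Choose $\kappa>0$ with $\|\alpha\|_*\le1-\kappa$ on $\overline V$, and a compact neighborhood $K^+\subset V$ of $K$. Let $h>0$ be small, and choose $\eps\le h^2$ so that the supremum in \eqref{eq:stable} is at most $h^2$. The set
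\begin{align*}
W=\Pi_\eps^{-1}(K^+)\subset\widehat M
\end{align*}
is compact. In the magnetic case, let $\tau$ be a primitive of $\sigma$ on $\widehat M$, and let $\lambda$ be any number so small that $|\lambda\tau(v)|\le\eps F(v)$ over $W$. In the geodesic case put $\tau=0$. Constants implied by $O(\cdot)$ do not depend on $h$, $\eps$, $\lambda$ or the curves considered.

\bigskip

\noindent For a curve $\gamma$ in $W$, let $\ell(\gamma)$ be $\eps$ times its $F$-length, and define
\begin{align*}
S(\gamma)=\ell(\gamma)+\eps\lambda\int_\gamma\tau-\int_\gamma\omega_\eps ,
\end{align*}
where $\omega_\eps$ is the closed form \eqref{eq:omega}. We call $\Pi_\eps\circ\gamma$ the \emph{shadow} of $\gamma$. It has length $O(\ell(\gamma))$. By Lemma \ref{lem:primitive},
\begin{align*}
S(\gamma)=\ell(\gamma)-\int_{\Pi_\eps\circ\gamma}\alpha+O(\eps)\,\ell(\gamma).
\end{align*}
Suppose that $\ell(\gamma)\le2h$. Let $\Delta\in\R^n$ be the displacement of the shadow, and let $z$ be a point within $O(h)$ of the shadow. Freezing the coefficients of $\alpha$ at $z$ and using \eqref{eq:stable}, we obtain
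\begin{align} \label{eq:short}
S(\gamma)=\ell(\gamma)-\alpha_z(\Delta)+O(h^2),\qquad \ell(\gamma)\ge\|\Delta\|-h^2 .
\end{align}

\begin{lem} \label{lem:compare}
The following hold when $h$ is small enough.
\begin{enumerate}
\item Let $\gamma$ be a curve in $W$ with $h\le\ell(\gamma)\le2h$, and let $c$ be the straight segment with the same endpoints as its shadow. Then
\begin{align*}
S(\gamma)\ge\tfrac12A(c)+\tfrac\kappa4\,\ell(\gamma).
\end{align*}
\item Let $c$ be a curve in $K$, and let $p,q\in\widehat M$ be such that $\Pi_\eps(p)$ and $\Pi_\eps(q)$ are within $O(h)$ of the initial and final points of $c$. Then there is a curve $\gamma$ in $W$ from $p$ to $q$ whose shadow, suitably parametrized, is uniformly $O(h)$-close to $c$, and for which
\begin{align*}
S(\gamma)\le2A(c)+O(h).
\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $A(c)=\|\Delta\|-\alpha_z(\Delta)+O(h^2)$ and $\alpha_z(\Delta)\le(1-\kappa)\|\Delta\|$. Hence \eqref{eq:short} gives both $S(\gamma)\ge A(c)-O(h^2)$ and $S(\gamma)\ge\kappa\ell(\gamma)-O(h^2)$. Average these inequalities and use $\ell(\gamma)\ge h$.

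(2) Cut $c$ into pieces of $\|\cdot\|$-length $h$, the last one possibly shorter. There are at most $1+A(c)/(\kappa h)$ pieces. For each division point, including the endpoints, choose a point of $\widehat M$ whose image under $\Pi_\eps$ is within $O(\eps)$ of it. Join consecutive points by minimizing geodesics. By \eqref{eq:stable}, each of these geodesics has $\ell\le\|\Delta\|+h^2\le 2h$. Its shadow is therefore $O(h)$-close to the corresponding piece $c'$, and it lies in $W$. By \eqref{eq:short}, its value of $S$ is at most $A(c')+O(h^2)$. The sum of these values is at most $(1+O(h))A(c)+O(h^2)$. Finally, join $p$ and $q$ to the two ends by minimizing geodesics, which have $\ell=O(h)$.
\end{proof}

\noindent By the class of a closed curve in $W$ we mean the class of its shadow.

\begin{prop} \label{prop:orbits}
If $h$ is small enough, there is a constant $C_1$ with the following property. For every positive word $w$ of length $N$, there is a closed geodesic $\gamma_w$ of the Finsler metric $F+\lambda\tau$, contained in the interior of $W$, which has the class of $w$ and has $F$-length at most $C_1N$.
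\end{prop}

\begin{proof}
Consider the closed curves in $W$ with the class of $w$. Apply Lemma \ref{lem:compare}(2), with $p=q$, to the concatenation of loops in $K$ that spells $w$. This gives such a curve with $S=O(N)$.

Any such curve $\gamma$ has $\ell(\gamma)\ge h$, since otherwise its shadow would lie in a ball contained in $V$. Cut $\gamma$ into pieces with $h\le\ell\le2h$. Lemma \ref{lem:compare}(1) then gives $S(\gamma)\ge\kappa\ell(\gamma)/4$. So a minimizing sequence for $S$ has bounded length, and after reparametrization a subsequence converges uniformly. Along it the class is preserved, length is lower semicontinuous, and integrals of smooth 1-forms converge. Hence $S$ has a minimizer $\gamma_w$. Its $F$-length is at most $C_1N$, with $C_1=O(1/\eps)$.

\bigskip

\noindent We claim that $\gamma_w$ lies in the interior of $W$. Cut it into pieces as above, and let $c$ be the closed polygon whose vertices are the images of the division points under $\Pi_\eps$. It is $O(h)$-close to the shadow of $\gamma_w$, so it lies in $V$ and has the class of $w$. We check that $c$ is $\eta$-tight, where $\eta$ is the constant of the trap.

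Let $c_1$ be a subarc of $c$ and $c_2$ a replacement for it. If $c_1$ contains no complete edge, then $A(c_1)=O(h)\leq\eta$. Otherwise let $\gamma_1$ be the subarc of $\gamma_w$ corresponding to the complete edges of $c_1$. By Lemma \ref{lem:compare}(1),
\begin{align*}
A(c_1)\le2S(\gamma_1)+O(h).
\end{align*}
By Lemma \ref{lem:compare}(2), there is a curve $\gamma_2$ in $W$ with the same endpoints as $\gamma_1$, whose shadow is $O(h)$-close to $c_2$, and with $S(\gamma_2)\le2A(c_2)+O(h)$. Substituting $\gamma_2$ for $\gamma_1$ does not change the class of $\gamma_w$. Therefore $S(\gamma_1)\le S(\gamma_2)$, and
\begin{align*}
A(c_1)\le4A(c_2)+O(h).
\end{align*}
The same argument, with $\gamma_1=\gamma_w$ and $\gamma_2$ closed, applies to a replacement for $c$ itself. The error $O(h)$ does not depend on $w$ or on the subarc. So for small $h$ the polygon is $\eta$-tight, and hence lies in $K$. The shadow of $\gamma_w$ is then within $O(h)$ of $K$, which proves the claim.

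\bigskip

\noindent Since $|\lambda\tau|\le\eps F$, the function $F+\lambda\tau$ is a Finsler metric on the interior of $W$. Since $\omega_\eps$ is closed, a change of $\gamma_w$ inside a small ball does not affect $\int\omega_\eps$. Thus short subarcs of $\gamma_w$ minimize the length of $F+\lambda\tau$, and $\gamma_w$ is a closed geodesic of this metric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Fix $h$ and $\eps$ as in Proposition \ref{prop:orbits}, and parametrize each $\gamma_w$ by $F$-arclength. In the geodesic case it is an orbit of the geodesic flow. In the magnetic case it is a unit speed trajectory for the field $\pm\lambda\sigma$, because locally these are the geodesics of the Randers metric $F+\lambda\tau$. The sign depends on conventions and is immaterial, as both signs of $\lambda$ are allowed.

Let $N$ be prime. The positive words of length $N$ other than $a^N$ and $b^N$ represent $(2^N-2)/N$ conjugacy classes, none of which is a proper power. Choose one word from each class. The curves $\gamma_w$ are then distinct closed orbits in $\widehat M$, each traversed once. Two of them project to the same orbit in $M$ only if they differ by a deck transformation. Only finitely many deck transformations, say $C_2$, move some point of the compact set $W$ into $W$. Hence in the geodesic case
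\begin{align*}
\mathcal P_F(C_1N)\ge\frac{2^N-2}{C_2N}.
\end{align*}
Since there is a prime between any integer $m\geq 2$ and $2m$, this proves the assertion about $\mathcal P_F$.

\bigskip

\noindent For the entropy, use a Riemannian distance on $M$ and its lift to $\widehat M$. Choose $r>0$ with the following two properties. First, distinct points of a fiber of $\widehat M\to M$ are more than $3r$ apart. Second, two closed unit speed curves in $W$ have the same class if their periods differ by at most $r$ and they are $r$-close up to the larger period. By the first property and continuity, two curves in $\widehat M$ that start $r$-close remain so as long as their projections to $M$ do.

The initial points of the $\gamma_w$ lie in $W$ and their periods lie in $[0,C_1N]$. By the pigeonhole principle there is a family of at least $2^N/(C_3N^2)$ of these curves whose initial points are pairwise $r$-close and whose periods differ by at most $r$. Here $C_3$ does not depend on $N$. The curves in this family have different classes, so their projections to $M$ are $(C_1N,r)$-separated. Therefore $h_\Top\ge(\log2)/C_1$.
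\end{proof}

\section{Example of a 5-Step Nilmanifold that Forces Entropy} \label{sec:five}

\noindent In this section we construct a trap for an arbitrary norm on the plane, using only cubic fields.

\begin{prop} \label{prop:plane}
For every norm on $\R^2$ there is a trap for which $d\alpha$ is a linear combination of $y\,dx\wedge dy$, $y^3\,dx\wedge dy$ and $x^2y\,dx\wedge dy$.
\end{prop}

\noindent The trap is a long thin rectangle with two horizontal slits. It costs almost no action to move to the right along the line $y=0$, to move to the left along the lines $y=\pm1$, or to make a U-turn between these lines at suitable places near the two ends. A loop can therefore choose, on each round, whether to return above or below the slits. Leaving these routes costs a definite amount.

\subsection{The magnetic field}

Identify the covector $\xi_1dx+\xi_2dy$ with $(\xi_1,\xi_2)$, and let $D$ be the unit ball of the dual norm. Define the \emph{slack} of a covector by $\slack(\xi)=1-\|\xi\|_*$. It is a concave function, and
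\begin{align} \label{eq:slack}
\|v\|-\xi(v)\ge\slack(\xi)\,\|v\| .
\end{align}
The construction has two small parameters: first $\nu<1/4$ is chosen, and then $\delta$. In this section $c_0$ and $C$ denote positive constants, possibly changing from line to line, that depend only on the norm. A subscript $\nu$ indicates dependence on $\nu$ as well.

\bigskip

\noindent The projection of $D$ to the first axis is $[-m_-,m_+]$, where $m_\pm=\|(\pm1,0)\|$. Write the slice of $D$ over $\xi_1$ as $[\psi_-(\xi_1),\psi_+(\xi_1)]$. The functions $\psi_\pm$ are continuous on $[-m_-,m_+]$. Since $\|(j,\pm1)\|=\max_{\xi_1}(j\xi_1\pm\psi_\pm(\xi_1))$, Legendre duality gives
\begin{align} \label{eq:duality}
\inf_{j\in\R}\big(\|(j,\pm1)\|-j\xi_1\big)=\pm\psi_\pm(\xi_1).
\end{align}
Take a broken line from a point of $D$ over $-m_-$, through the origin, to a point of $D$ over $m_+$, and round off its corner at the origin. The result is the graph of a smooth function $\psi_0$ with
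\begin{align*}
\slack(\xi_1,\psi_0(\xi_1))\ge c_0\min(m_+-\xi_1,\ m_-+\xi_1).
\end{align*}
For $|y|\le4/3$, let $\chi(y)$ be the distance from $y$ to $\{-1,0,1\}$, and put
\begin{align*}
P(y)=-m_-+(m_++m_-)(1-y^2)^2,\qquad R_\pm=\psi_\pm\circ P,\qquad R_0=\psi_0\circ P .
\end{align*}
Then $P(0)=m_+$, $P(\pm1)=-m_-$, and
\begin{align} \label{eq:base slack}
\slack(P(y),R_0(y))\ge c_0\,\chi(y)^2 .
\end{align}
Choose smooth even functions $u_\pm$, compactly supported in $\{0<|y|<1\}$, such that on this set
\begin{align*}
R_-<R_0+u_-\le R_0\le R_0+u_+<R_+,
\end{align*}
and such that
\begin{align} \label{eq:u}
\int_0^1|R_\pm-R_0-u_\pm|\,dy\le\nu .
\end{align}

\bigskip

\noindent Introduce the slow variable $s=\delta x$ and the polynomial $Q(s)=(3s-s^3)/2$. We work on the rectangle $|s|\le7/4$, $|y|\le4/3$. There $|Q|<1$ except for $Q(\pm1)=\pm1$. Put $t=\sgn(y)Q(s)$ and
\begin{align*}
R(x,y)=R_0(y)+\frac{1+t}2\,u_+(y)+\frac{1-t}2\,u_-(y),\qquad \alpha_0=P\,dx+R\,dy .
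\end{align*}
The function $R$ is smooth because $u_\pm$ vanish near $y=0$. The field $d\alpha_0$ need not be polynomial, but a small correction makes it so. Define
\begin{gather*}
f(x,y)=\int_0^yR(x,y')\,dy',\qquad I=\frac12\int_0^1(u_+-u_-),\\
k(y)=\frac12\int_0^{|y|}(u_+-u_-)-Iy^2,
\end{gather*}
and set
\begin{align} \label{eq:alpha}
\alpha_1=\big(P(y)-\delta IQ'(s)y^2\big)dx+df=\alpha_0+\delta Q'(s)k(y)\,dx,\qquad \alpha=(1-\delta^{3/2})\alpha_1 .
\end{align}
The first expression for $\alpha_1$ gives
\begin{align*}
d\alpha_1=\big(2\delta IQ'(\delta x)\,y-P'(y)\big)\,dx\wedge dy,
\end{align*}
so $d\alpha$ has the form required in Proposition \ref{prop:plane}. Note that $k$ vanishes at $0$ and $\pm1$, and that $|f|\le C$ and $|I|\le C$.

\begin{lem} \label{lem:slack}
If $\delta$ is small enough, depending on $\nu$, then $\slack(\alpha)>0$ on the closed rectangle. Moreover $\slack(\alpha)\ge c_0(1-|Q(s)|)\chi(y)^2$ everywhere on it, and $\slack(\alpha)\ge c_0\chi(y)^2$ where $|y|\ge1$.
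\end{lem}

\begin{proof}
We first consider $\alpha_0$. Where $|y|\ge1$ it equals $(P,R_0)$, and \eqref{eq:base slack} applies. In general
\begin{align*}
\alpha_0=\frac{1-|t|}2(P,R_0)+\frac{1-|t|}2(P,R_0+u_++u_-)+|t|\,(P,R_0+u_\pm),
\end{align*}
where the last sign is that of $t$. All three covectors belong to $D$, so concavity gives $\slack(\alpha_0)\ge c_0(1-|Q|)\chi^2$.

We also have $\slack(\alpha_0)\ge c_\nu\chi^2$ everywhere. Off the supports of $u_\pm$ this is \eqref{eq:base slack}. On these compact supports, $\alpha_0$ lies between the two points $(P,R_0+u_\pm)$, which stay in a compact subset of the interior of $D$.

Since $|k|\le C_\nu\chi$, it follows that
\begin{align*}
\|\alpha_1\|_*\le1-\slack(\alpha_0)+C_\nu\delta\chi\le1-\tfrac12\slack(\alpha_0)+C'_\nu\delta^2 .
\end{align*}
Multiplying by $1-\delta^{3/2}$, we get $\slack(\alpha)>\frac12\slack(\alpha_0)\geq 0$ for small $\delta$.
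\end{proof}

\subsection{Estimates for the action}

Define
\begin{align*}
V&=\{|s|<7/4,\ |y|<4/3\}\setminus\{|s|\le1/2,\ |y|=1/2\},\\
K&=\{|s|\le3/2,\ |y|\le5/4\}\setminus\{|s|<5/8,\ 3/8<|y|<5/8\},\\
U&=\{|s|\le1/2,\ |y|<1/2\},\\
E&=\{|s|\le1/2,\ |y|\le\nu\}.
\end{align*}
Thus $V$ is a rectangle with two slits, $U$ is the corridor between the slits, and $E$ is a thin strip along the middle of $U$. The group $\pi_1(V,0)$ is free on the counterclockwise loop $a$ around the upper slit and the clockwise loop $b$ around the lower slit. Both loops pass through $U$ from left to right. We take $\varphi$ to be the identity. Since $E$ is convex, a curve with both endpoints in $E$ also represents an element of $\pi_1(V,0)$.

\begin{lem} \label{lem:estimates}
There is $\beta>0$, depending only on the norm, such that the following hold when $\nu$, and then $\delta$, are small enough.
\begin{enumerate}
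\item A curve in $V$ with endpoints in $E$ that leaves $K$ has action at least $\beta$.
\item A curve in $U\setminus E$ that joins the two ends of $U$ has action at least $\beta$.
\item Any point of $E$ can be joined to any point of $E$ by curves in $K$ representing $a$ and $b$, each of action at most $\beta/20$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We use \eqref{eq:slack} and Lemma \ref{lem:slack}. There are three ways to leave $K$. A curve that reaches $|y|>5/4$ crosses a strip $9/8\le|y|\le5/4$. A curve that enters one of the two boxes removed from $K$ travels a distance at least $1/8$ in the set $\{|s|\le3/4,\ 1/4\le|y|\le3/4\}$. On these sets the slack is at least $c_0$, so in both cases the action is at least $c_0$.

In the remaining case the curve reaches $|s|>3/2$. It then has a subarc $c$ in $\{|s|\ge5/4\}$, of diameter at least $1/(4\delta)$, whose endpoints have the same $x$-coordinate. Along $c$ the slack is at least $c_0\chi^2$. Let $r<1/2$ be a small constant. If $\chi\ge r$ at some point of $c$, then $\chi\ge r/2$ on a piece of $c$ of length $r/2$, and $A(c)\ge c_0r^3$. Otherwise $c$ stays within $r$ of a single line $y=y_0$ with $y_0\in\{-1,0,1\}$. By \eqref{eq:alpha}, along $c$ we have
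\begin{align*}
\|\alpha-P(y_0)\,dx-df\|_*\le C(r+\delta).
\end{align*}
Fix $r$, depending only on the norm, so that the right side is at most $1/2$ for small $\delta$. Since $\int_cdx=0$,
\begin{align*}
A(c)\ge\frac12\int\|\dot c\|-2\max|f|\ge\frac{c_0}\delta-C,
\end{align*}
which exceeds $1$ for small $\delta$. This proves (1) with $\beta$ independent of $\nu$ and $\delta$.

\bigskip

\noindent (2) On $U\setminus E$ the slack is at least $c_0\nu^2$, and the curve has length at least $1/\delta$. Its action is at least $c_0\nu^2/\delta$, which exceeds $\beta$ for small $\delta$.

\bigskip

\noindent (3) By \eqref{eq:duality}, continuity and compactness, there are step functions $j_\pm$ on $[-1,1]$, independent of $\delta$, such that
\begin{align} \label{eq:slopes}
\|(j_\pm(y),\pm1)\|-j_\pm(y)P(y)\le\pm R_\pm(y)+\nu .
\end{align}
An \emph{upward turn} is a polygonal curve with velocity $(j_+(y),1)$ that joins two consecutive lines among $y=-1,0,1$. A \emph{downward turn} is defined in the same way with velocity $(j_-(y),-1)$. Along a turn $x$ changes by at most $C_\nu$, so $s$ changes by at most $C_\nu\delta$.

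The curve representing $a$ is as follows. From the initial point move vertically to $y=0$, then to the right until $s=1$. Make an upward turn to $y=1$ and move to the left until $s=-1$. Make a downward turn to $y=0$, move to the right, and finish with a vertical segment. The curve representing $b$ is similar, with a downward turn to $y=-1$ at $s=1$ and an upward turn at $s=-1$. Both curves lie in $K$ when $\delta$ is small.

The vertical segments have action at most $C\nu$. On the horizontal segments $k=0$, so $\alpha_1(\dot c)=\|\dot c\|$, and their total action is at most $\delta^{3/2}\cdot C/\delta$. Each upward turn is made where $t=1+O_\nu(\delta)$, and each downward turn where $t=-1+O_\nu(\delta)$. Along a turn we therefore have $\alpha=(P,R_0+u_\pm)+O_\nu(\delta)$, with the sign of the turn. By \eqref{eq:slopes} and \eqref{eq:u}, the action of a turn is at most $2\nu+O_\nu(\delta)$. The total action is at most $C\nu+C_\nu\delta^{1/2}$, which can be made less than $\beta/20$.
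\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:plane}]
We show that $(V,K,\alpha,\varphi)$ is a trap with $\eta=\beta/2$. Let $c$ be an $\eta$-tight closed curve, of period $T$, freely homotopic to a positive word $w$ of length $N$.

In the universal cover of $V$, each lift of the corridor $U$ separates a left side from a right side. Spell the periodic word $\cdots www\cdots$ with the loops at the origin constructed in Lemma \ref{lem:estimates}(3), and lift the resulting curve. It passes through a sequence of lifts $U_i$, $i\in\Z$, always from left to right. Having left $U_i$ on the right, it could return only through the right end, and it never does so. Hence the $U_i$ are distinct, and $U_l$ separates $U_i$ from $U_j$ whenever $i<l<j$. Let $E_i\subset U_i$ be the lift of $E$. The deck transformation corresponding to $w$ sends $U_i$ to $U_{i+N}$, and $c$ has a lift $\tilde c$, defined on $\R$, on which this transformation acts as the time shift by $T$.

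\bigskip

\noindent Suppose that $\tilde c$ meets none of the $E_i$. In $m$ periods it crosses at least $mN-O(1)$ of the corridors $U_i$. Letting $m\to\infty$ and using Lemma \ref{lem:estimates}(2), we get $A(c)\ge\beta N$. But $c$ has a replacement of action at most $\beta N/20$, so \eqref{eq:tight} gives $\beta N\le\beta N/5+\beta/2$, which is false. After shifting the time and the indices we may therefore assume that $\tilde c(0)\in E_0$, and so $\tilde c(T)\in E_N$.

By Lemma \ref{lem:estimates}(3) and \eqref{eq:tight}, a subarc $c_1$ of $\tilde c|_{[0,T]}$ that runs from $E_i$ to $E_j$, with $j>i$, satisfies
\begin{align} \label{eq:between}
A(c_1)\le\frac{\beta(j-i)}5+\frac\beta2 .
\end{align}
Put $t_0=0$. Suppose that $i<N$ and that $t_i<T$ has been chosen with $\tilde c(t_i)\in E_i$. Let $t_{i+1}\le T$ be the first later time at which $\tilde c$ belongs to some $E_j$ with $j>i$. On $[t_i,t_{i+1}]$ the curve crosses $U_l$ without meeting $E_l$ for each $l$ with $i<l<j$, so its action there is at least $\beta(j-i-1)$. This is compatible with \eqref{eq:between} only if $j=i+1$. We thus obtain times $t_0<\dots<t_N$ with $\tilde c(t_i)\in E_i$, and we may replace $t_N$ by $T$.

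By \eqref{eq:between}, the action of $c$ on each interval $[t_i,t_{i+1}]$ is less than $\beta$. By Lemma \ref{lem:estimates}(1), $c$ is contained in $K$.
\end{proof}

\subsection{The example}

Let $\B_5$ be the span of the forms
\begin{align*}
B^{(i,j)}=\frac{x^iy^j}{i!\,j!}\,dx\wedge dy,\qquad (i,j)\in J .
\end{align*}
This space is invariant under translations and dilations, and it contains the three fields in Proposition \ref{prop:plane}. That proposition and Theorem \ref{thm:criterion} give the following.

\begin{cor} \label{cor:five}
Every closed connected manifold with a $\B_5$-structure forces entropy.
\end{cor}

\begin{proof}[Proof of Theorem \ref{thm:ten}]
In the basis $X,Y,Z_{ij}$ dual to $e_1,e_2,-\theta(B^{(i,j)})$, the structure equations \eqref{eq:structure} become the brackets \eqref{eq:the algebra}. So $G=G(\B_5)$, and $\mathrm{pr}$ is the projection to $G/[G,G]=\R^2$. The image of $\Gamma$ in $G/[G,G]$ is a lattice \cite[Chapter II]{raghunathan}. Hence the inclusion $\Gamma\to G$ is a $\B_5$-structure on $\Gamma\backslash G$, and Corollary \ref{cor:five} applies.
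\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:magnetic}]
The cover $\widehat M=(\Gamma\cap[G,G])\backslash G$ is a bundle over $\R^2$ with fiber the torus $(\Gamma\cap[G,G])\backslash[G,G]$. The class of $\sigma$ restricts to zero on this fiber, so $\sigma$ is exact on $\widehat M$. By Theorem \ref{thm:criterion} and Proposition \ref{prop:plane}, the unit speed flow of $(M,g,\lambda\sigma)$ has positive entropy for all small $\lambda$. This is the first assertion.

Now let $\sigma$ be exact. Since $\Gamma$ is amenable, the critical value of the universal cover coincides with the strict critical value \cite{fathi_maderna}. On every energy level above the strict critical value, the magnetic flow is conjugate to a time change of the geodesic flow of a Finsler metric on $M$ \cite{cipp}. That geodesic flow has positive entropy by Theorem \ref{thm:ten}, and positivity of entropy is preserved by time changes of flows without fixed points \cite{ohno}.
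\end{proof}

\section{Examples of 4-Step Nilmanifolds that Force Entropy} \label{sec:four}

\noindent To reach step four we need a trap with a quadratic field. We construct one in $\R^6$ for norms close to the Euclidean norm, and then reduce to this case by Dvoretzky's theorem. Let $\B_4$ be the space of all closed 2-forms on $\R^6$ whose coefficients are polynomials of degree at most two. The group $G(\B_4)$ is 4-step nilpotent.

\subsection{A trap with a quadratic field}

\begin{prop} \label{prop:six}
There is $\kappa>0$ such that every norm on $\R^6$ with $|v|\le\|v\|\le(1+\kappa)|v|$ has a trap with $d\alpha\in\B_4$.
\end{prop}

\begin{proof}
Identify $\R^6$ with $\mathbb C^3$, with coordinates $z_j=x_j+iy_j$. Let $\mathbb T$ be the torus $|z_1|=|z_2|=|z_3|=1$, and let $\chi(z)$ now denote the distance from $z$ to $\mathbb T$. Define
\begin{align*}
\alpha_0=\frac1{2\sqrt3}\sum_{j=1}^3(3-|z_j|^2)(x_j\,dy_j-y_j\,dx_j).
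\end{align*}
The function $r(3-r^2)/2$ has a nondegenerate local maximum, equal to $1$, at $r=1$. Hence near $\mathbb T$ we have $|\alpha_0|^2\le1-c_0\chi^2$ for some $c_0>0$, and the vector dual to $\alpha_0$ is $iz/\sqrt3+O(\chi)$.

Let $H(z)=\operatorname{Re}\big((z_1-z_2)\bar z_3\big)$, and let $\zeta$ be the 1-form $\zeta_z(v)=dH_z(-iv)$. Then $\zeta_z(iz)=2H(z)$. The form $\alpha_1=\alpha_0-\mu H\zeta$, where $\mu>0$, has coefficients of degree at most three. Near $\mathbb T$,
\begin{align*}
|\alpha_1|^2\le1-c_0\chi^2-\frac4{\sqrt3}\,\mu H^2+C\mu|H|\chi+C\mu^2H^2 .
\end{align*}
Fix $\mu$ so small that this implies
\begin{align} \label{eq:calibration}
|\alpha_1|^2\le1-\tfrac12c_0\chi^2-\mu H^2 .
\end{align}

\bigskip

\noindent The set $\Sigma=\mathbb T\cap\{H=0\}$ is invariant under the circle action $z\mapsto e^{i\vartheta}z$. Along $\Sigma$, the form $\alpha_1$ is dual to the unit vector field $iz/\sqrt3$ tangent to the orbits. In the coordinates $\phi_j=\arg(z_j\bar z_3)$ on the flat 2-torus $\mathbb T/S^1$, the quotient of $\Sigma$ is
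\begin{align*}
\Upsilon=\{\cos\phi_1=\cos\phi_2\}=\{\phi_1=\pm\phi_2\}.
\end{align*}
This is a graph made of two circles meeting in two points, so $\pi_1(\Upsilon)$ is free of rank three.

Since $\Sigma$ is homeomorphic to $\Upsilon\times S^1$, it is a neighborhood retract. Choose a bounded connected open neighborhood $V$ of $\Sigma$ such that $\overline V$ retracts onto $\Sigma$ and \eqref{eq:calibration} holds on $\overline V$. Define $\varphi$ by composing the map on fundamental groups induced by $\overline V\to\Sigma\to\Upsilon$ with a surjection from $\pi_1(\Upsilon)$ onto the free group on $a,b$. Let $K\subset V$ be the closed $\varrho$-neighborhood of $\Sigma$ for some small $\varrho>0$, and put $\alpha=(1-\kappa)\alpha_1$. Then $d\alpha\in\B_4$ and $\|\alpha\|_*\le1-\kappa$. All constants below are independent of $\kappa\in(0,1)$ and of the norm.

\bigskip

\noindent We first show that motion in $\Sigma$ costs little. Take a path of length $L$ in $\Upsilon$, parametrized at constant speed by $t\in[0,1]$. Lift it to $\Sigma$ orthogonally to the circle orbits, and multiply the lift by $e^{iut/\sqrt3}$, where $u>0$. The resulting curve has action at most
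\begin{align*}
(1+\kappa)\sqrt{u^2+L^2}-(1-\kappa)u\le2\kappa u+L^2/u .
\end{align*}
By choosing $u$ between $(1+L)/\sqrt\kappa$ and $(1+L)/\sqrt\kappa+2\pi\sqrt3$, we can prescribe the lifts of both endpoints, and the action is at most $C\sqrt\kappa\,(1+L)$.

The map $\overline V\to\Upsilon$ is uniformly continuous. So the image in $\Upsilon$ of a curve of Euclidean length $L$ is homotopic, with fixed endpoints, to a path of length at most $C(1+L)$. Consequently, a curve in $V$ of length $L$ that is closed, or has its endpoints in $\Sigma$, has a replacement in $\Sigma$ of action at most
\begin{align} \label{eq:cheap}
C\sqrt\kappa\,(1+L).
\end{align}
Uniform continuity also gives $L_0\in(0,\varrho/2]$ such that every closed curve of nontrivial class has length at least $L_0$.

\bigskip

\noindent For $0<r\leq\varrho$, let $m(r)$ be the minimum of $1-|\alpha_1|$ over the points of $\overline V$ at distance at least $r$ from $\Sigma$. It is positive by \eqref{eq:calibration}, and a curve of length $L$ through such points has action at least $m(r)L$. Put $\beta=\varrho\,m(\varrho/2)/2$ and $r=\beta/64<\varrho/2$.

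Let $c$ be a closed curve of positive class that leaves $K$. Suppose first that $c$ comes within distance $r$ of $\Sigma$. Then it has a subarc $c_1$ that leaves $K$, stays at distance at least $r$ from $\Sigma$, and has its endpoints at distance exactly $r$. The length $L$ of $c_1$ is at least $L_0$, and
\begin{align*}
A(c_1)\ge\max\big(\beta,\ m(r)L\big)\ge\tfrac12\beta+\tfrac12m(r)L .
\end{align*}
Join the endpoints of $c_1$ to $\Sigma$ by segments of length $r$. Each has action at most $2r$ in either direction. By \eqref{eq:cheap}, $c_1$ has a replacement $c_2$ with $4A(c_2)\le\beta/4+C\sqrt\kappa\,(1+L)$.

If $c$ does not come within distance $r$ of $\Sigma$, take $c_1=c$ and let $L\geq L_0$ be its length. Then $A(c_1)\ge m(r)L$, and there is a replacement with $4A(c_2)\le C\sqrt\kappa\,(1+L)$.

In both cases, provided that $\kappa$ is small enough,
\begin{align*}
A(c_1)-4A(c_2)\ge\tfrac12m(r)L-C\sqrt\kappa\,(1+L)\ge\tfrac14m(r)L_0 .
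\end{align*}
So $c$ is not $\eta$-tight for $\eta=m(r)L_0/8$, and $(V,K,\alpha,\varphi)$ is a trap.
\end{proof}

\subsection{The examples}

We use Dvoretzky's theorem in its form for convex bodies that need not be symmetric. For Riemannian or reversible Finsler metrics, the symmetric case \cite{dvoretzky} suffices.

\begin{thm}[\cite{dvoretzky}, \cite{larman_mani}; see also \cite{klartag_moshe}] \label{thm:dvoretzky}
For every $n$ and $\kappa'>0$ there is an integer $r$ with the following property. Every convex body in $\R^r$ containing the origin in its interior has an $n$-dimensional linear section that lies between two Euclidean balls of that subspace, centered at the origin, whose radii have ratio at most $1+\kappa'$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Passing to a finite cover does not change the entropy, and a periodic orbit has a bounded number of lifts, none of smaller period. So we may assume that $\pi_1(M)$ itself surjects onto one of the two groups.

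Suppose that it surjects onto $\mathcal N_{2,5}$. Since $G(\B_5)$ is 5-step, sending the two generators to $\exp X$ and $\exp Y$ defines a homomorphism $\mathcal N_{2,5}\to G(\B_5)$. This gives a $\B_5$-structure on $M$ with $\Lambda=\Z^2$, and Corollary \ref{cor:five} applies.

\bigskip

\noindent Next let $\kappa$ be as in Proposition \ref{prop:six}, and let $r=r_0$ be given by Theorem \ref{thm:dvoretzky} for $n=6$ and $\kappa'=\kappa/2$. Suppose that $\pi_1(M)$ surjects onto $\mathcal N_{r,4}$, and let $F$ be a Finsler metric on $M$. The surjection $\pi_1(M)\to\mathcal N_{r,4}\to\Z^r$ defines a cover $M'\to M$ and a stable norm on $\R^r$. Let $\Omega$ be its unit ball.

Apply Theorem \ref{thm:dvoretzky} to the polar body of $\Omega$. Sections of the polar body are polar to projections of $\Omega$. Hence there is a linear map $L:\R^r\to\R^6$ such that $L(\Omega)$ lies between two balls centered at the origin whose radii have ratio at most $1+\kappa/2$. After rescaling $L$ and perturbing it slightly, we may assume that its matrix is rational and that
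\begin{align} \label{eq:round}
\{|v|\le(1+\kappa)^{-1}\}\subset L(\Omega)\subset\{|v|\le1\}.
\end{align}
Then $\Lambda=L(\Z^r)$ is a lattice in $\R^6$. Send the $i$th generator of $\mathcal N_{r,4}$ to any element of $G(\B_4)$ whose image under $\mathrm{pr}$ is the $i$th column of $L$. Since $G(\B_4)$ is 4-step, this defines a homomorphism, and hence a $\B_4$-structure on $M$.

The corresponding cover $\widehat M$ is the quotient of $M'$ by $\Z^r\cap\ker L$, which is a lattice in $\ker L$. The distance between two points of $\widehat M$ is the least distance between their lifts to $M'$. It follows that the stable norm of $\widehat M$ is the quotient norm, whose unit ball is $L(\Omega)$. By \eqref{eq:round}, Proposition \ref{prop:six} provides a trap for this norm. Theorem \ref{thm:criterion} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:free}]
The group $\mathcal N_{r,k}$ surjects onto $\mathcal N_{2,5}$ if $r\ge2$ and $k\ge5$, and onto $\mathcal N_{r_0,4}$ if $r\ge r_0$ and $k=4$. By Theorem \ref{thm:free}, this proves the last assertion and gives examples in every step $k\geq4$. The product of the manifold of Theorem \ref{thm:ten} with a torus has a $\B_5$-structure, so Corollary \ref{cor:five} gives examples in every dimension $n\geq10$.
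\end{proof}

\noindent {\bf Remark.} The 3-step groups $G(\B)$ come from fields with affine coefficients, and such a field admits no trap, for any norm. Indeed, suppose there were one, and minimize $A$ among the closed curves of class $a$ in a compact neighborhood $K^+\subset V$ of $K$. Every minimizer is tight and so lies in $K$. When $d\alpha$ is affine, the action of a translate of a closed curve is an affine function of the translation vector, as long as the curve is moved within $V$. We could therefore translate a minimizer, without increasing its action, until it leaves $K$ but remains in $K^+$. This is a contradiction. Whether some 3-step nilmanifold forces entropy, for instance the quotient of the group of $4\times4$ unipotent upper triangular matrices used in \cite{but_gel} and \cite{epstein}, remains open.

\end{document}
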